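\documentclass{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[title]{appendix}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{connlemma}{Connectedness Lemma}
\theoremstyle{definition}
\newtheorem{Def}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

\title{The codimension of collapse under positive pinching}
\author{Claude}
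\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that simply connected manifolds with uniformly pinched positive sectional curvature can collapse by at most four dimensions. The reason is that a closed odd-dimensional positively curved manifold with $T^5$-symmetry has finite second homotopy group. Both constants are optimal.
\end{abstract}

\section{Introduction}

In 1959, Klingenberg showed that closed simply connected manifolds of even dimension with $0<\delta\le\sec\le1$ cannot collapse \cite{Kli59}. The Aloff--Wallach spaces \cite{AW75} show that in odd dimensions they can, which raises the question of how many dimensions may be lost. Fukaya conjectured that the answer is one \cite{Fuk90}. This is false: there are uniformly pinched sequences of Eschenburg and Bazaikin spaces that lose three and four dimensions, see \cite{Put99,PRT99,PT99}. To our knowledge, it has remained open whether there is any bound independent of the dimension. We prove

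\begin{maintheorem}\label{main:collapse}
Let $M_i$ be closed simply connected Riemannian $n$-manifolds with $0<\delta\le\sec\le 1$, converging to a space $X$ in the Gromov--Hausdorff sense. Then $\dim X\ge n-4$.
\end{maintheorem}

A collapse by $k$ dimensions takes place along the orbits of a $k$-torus \cite{CFG92,Ron96}, and it requires the second homotopy group to be infinite \cite{FR99,PT99}. Theorem \ref{main:collapse} is therefore a consequence of

\begin{maintheorem}\label{main:pi2}
Let $M$ be a closed positively curved manifold of odd dimension on which $T^5$ acts effectively by isometries. Then $\pi_2(M)$ is finite. In particular $b_2(M)=0$.
\end{maintheorem}

Neither constant can be improved. The Berger space $B^{13}=SU(5)/Sp(2)\cdot S^1$ has $T^4$-symmetry and $b_2=1$, and its $9$-dimensional orbit space is a limit of uniformly pinched simply connected $13$-manifolds. We recall the construction in Appendix \ref{sec:example}.

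The known general estimate for the limit is $\dim X\ge\frac{n-1}2$, due to Rong \cite{Ron99}, see also \cite[Theorem 4.1]{Ron02}. It rests on the maximal symmetry rank theorem of Grove and Searle \cite{GS94}, and it is sharp if the fundamental groups are allowed to grow.

In the simply connected case, every result forcing $b_2=0$ under a symmetry assumption gives a better estimate. The classification theorems of Wilking \cite{Wil03} bound $n-\dim X$ by roughly $\frac n6$ for large $n$, and the periodicity results of Kennard \cite{Ken14} lead to a bound of order $\log n$.

Tori of rank independent of $n$ were first treated by Kennard, Wiemeler and Wilking \cite{KWW21}, who determined the rational cohomology of the fixed point components of $T^5$. The rank was lowered to four by Nienhaus \cite{Nie22} and to three by Nienhaus and Wulle \cite{NW26}. To pass from fixed point components to the Betti numbers of $M$, this line of work uses a further hypothesis, such as vanishing odd cohomology or connected isotropy groups \cite{KWW21,KWW22,DKK26}. The actions produced by a collapse have no fixed points, and we have no control over their finite isotropy groups, so it matters that Theorem \ref{main:pi2} makes no such assumption.

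For arbitrary fundamental groups, the conclusion is that a collapse by five or more dimensions disappears on the universal covers:

\begin{maincor}\label{main:covers}
Let $M_i$ be closed Riemannian $n$-manifolds with $0<\delta\le\sec\le1$, converging to a space of dimension at most $n-5$. Then for large $i$ the universal cover of $M_i$ has injectivity radius at least $i_0(n,\delta)>0$.
\end{maincor}

The Klingenberg--Sakai conjecture, which predicted a lower bound for the injectivity radius of $\delta$-pinched metrics on a fixed simply connected manifold, was recently disproved on $S^2\times S^3$ \cite{KSa,KSb}. With enough symmetry one does not even need to fix the manifold:

\begin{maincor}\label{main:finite}
Closed simply connected Riemannian $n$-manifolds with $0<\delta\le\sec\le1$ and an effective isometric $T^5$-action have injectivity radius at least $i_0(n,\delta)>0$. They fall into finitely many diffeomorphism types.
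\end{maincor}

Here is an outline of the proof of Theorem \ref{main:pi2}. Suppose $\xi$ is an equivariant line bundle with $c_1(\xi)\ne0$. An argument with the equivariant first Pontryagin class, due to \cite{NW26}, shows that $c_1(\xi)$ vanishes rationally on the fixed point components of all $3$-dimensional subtori. On such a component the equivariant Chern class is an element of $\ft^*$, which we call its colour. To compare colours we use the set of orbits of dimension at most two, much as the one-skeleton is used in GKM theory, cf.\ \cite{GW15}. Equivariant formality is replaced by a Synge-type estimate: closed geodesics in the orbit space of a $d$-torus have, after a perturbation, index at least $d$. This yields points where different colours meet.

In a counterexample of minimal dimension, the weights at such a point are very restricted, and twelve of the fifteen involutions in the isotropy torus have fixed point components of codimension exactly $\frac{n-1}{2}$. Since the $2$-torsion of $T^5$ is small, two such points on a suitable fixed point component of a $2$-torus share two of these involutions. Wilking's Connectedness Lemma then places them on a common submanifold of a single colour. Doing this for three points gives a linear relation between three independent characters, which is the contradiction.

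\section{Torus actions}

Manifolds are connected, and cohomology has rational coefficients. For an action of a torus $T$ we write $T_p$ for the isotropy group of $p$, $H_p$ for its identity component and $\fh_p\subset\ft$ for its Lie algebra. On a closed manifold there are only finitely many isotropy groups, and hence only finitely many fixed point sets of subgroups. Characters are identified with elements of $H^2(BT)\subset\ft^*$.

A closed positively curved manifold has finite fundamental group, and in odd dimensions it is orientable by Synge's theorem. We will often use the following result \cite[Theorem 2.1]{Wil03}. The fact that the intersection in (2) is nonempty is Frankel's theorem \cite{Fra61}.

\begin{connlemma}
Let $M^n$ be closed and positively curved, and let $N_1,N_2$ be closed totally geodesic submanifolds of codimensions $k_1\le k_2$.
\begin{enumerate}
\item The inclusion $N_1\to M$ is $(n-2k_1+1)$-connected.
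\item If $k_1+k_2\le n$, then $N_1\cap N_2\ne\emptyset$ and the inclusion $N_1\cap N_2\to N_2$ is $(n-k_1-k_2)$-connected.
\end{enumerate}
\end{connlemma}

We also need the Sylvester--Gallai theorem: if finitely many lines through the origin span $\R^3$, then some plane contains exactly two of them.

\subsection{Preliminaries: twisted loops}

In this subsection $N^n$ is closed and positively curved, and $T$ is a $d$-torus acting on it isometrically with finite kernel. Put
\[
\LL=\{(\gamma,g)\in H^1([0,1],N)\times T : \gamma(1)=g\gamma(0)\},\qquad E(\gamma,g)=\frac12\int_0^1|\dot\gamma|^2 .
\]
For fixed $g$ this is the path space used by Grove to study isometry-invariant geodesics \cite{Gro73}. The zero set of $E$ is the compact set $I=\{(p,g): gp=p\}$, and the sets $\{E<\eta\}$ form a neighbourhood basis of $I$. The next lemma is Synge's argument with $g$ allowed to vary, combined with Morse theory as in \cite{Wil03}.

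\begin{lemma}\label{synge}
Let $j<d$ and let $U$ be a neighbourhood of $I$. Every map $u\colon(\DD^j,\partial \DD^j)\to(\LL,I)$ is homotopic, relative to the boundary, to a map into $U$.
\end{lemma}

\begin{proof}
Choose $a>0$ with $E\circ u<a$, and $0<\eta<a/4$ with $\{E<4\eta\}\subset U$. Fix $k>d$ such that $\sqrt{6a/k}$ is less than the injectivity radius of $N$. Let $W\subset N^k\times T$ be the open set where
\[
E(p,h):=\frac k2\sum_{i\in\Z/k}\operatorname{dist}(p_i,hp_{i+1})^2<3a .
\]
This function is smooth on $W$. To $(p,h)\in W$ we assign $(\gamma,h^k)\in\LL$, where $\gamma$ is the broken geodesic with $\gamma(i/k)=h^ip_i$. The assignment preserves $E$ and is a finite covering of its image. The usual shortening process \cite[\S16]{Mil63} deforms $u$ into this image, fixing the boundary and not increasing $E$. After lifting, we may regard $u$ as a map to $W$.

\emph{Step 1: a perturbation.} Embed $N^k$ in some $\R^m$ and let $f=E+\rho$, where $\rho$ is a linear function on $\R^m$. Let $Z\subset W$ be the set of $(p,h)$ such that some $0\ne Y\in\ft$, viewed as a Killing field, vanishes at all $p_i$. Zero sets of nonzero Killing fields have codimension at least two, so $Z$ is a finite union of submanifolds of dimension at most $(n-2)k+d<nk$. At a given point, the vanishing of $df$ in the directions of $N^k$ imposes $nk$ independent affine conditions on $\rho$. The pairs (point of $Z$, $\rho$) satisfying them form finitely many manifolds of dimension less than $m$. Hence for almost every $\rho$ the function $f$ has no critical point in $Z$. We choose such a $\rho$ with $C^2$-norm less than $\eps$ on $N^k$.

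\emph{Step 2: for small $\eps$, every critical point of $f$ with $\eta\le E\le2a$ has index at least $d$.} Below, $C$ and $c$ denote positive constants depending only on $N,k,a,\eta$. Let $(\gamma,g)$ correspond to such a critical point, and extend $\gamma$ to $\R$ by $\gamma(t+1)=g\gamma(t)$. Call a continuous, piecewise smooth field $V$ along $\gamma$ periodic if $V(t+1)=g_*V(t)$. Every $Y\in\ft$ restricts to a periodic field. For periodic $V$ and $Y\in\ft$ put
\[
\sigma_s(t)=\exp_{\gamma(t)}(sV(t)),\qquad \gamma_s(t)=e^{stY}\sigma_s(t),
\]
so that $|\dot\gamma_s|=|\dot\sigma_s+sY(\sigma_s)|$. The points $\gamma_s(i/k)$ are the break points belonging to
\[
p_i(s)=h^{-i}\sigma_s(i/k),\qquad h(s)=e^{sY/k}h,
\]
which is a geodesic in $N^k\times T$. Along it $E$ is at most the energy $e(s)$ of $\gamma_s$, with equality at $s=0$. We compute
\begin{align*}
e'(0)&=\int_0^1\ip{V'+Y}{\dot\gamma},\\
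e''(0)&=\int_0^1|V'+Y|^2+2\ip{\nabla_VY}{\dot\gamma}-R(V,\dot\gamma,\dot\gamma,V).
\end{align*}
As $Y$ is Killing, $\ip{\nabla_VY}{\dot\gamma}=-\ip{Y'}{V}$. As $\ip YV$ is continuous and periodic, integration by parts gives
\begin{equation}\label{second}
e''(0)=\int_0^1|V'+Y|^2+2\ip{Y}{V'}-R(V,\dot\gamma,\dot\gamma,V).
\end{equation}
Since $\rho$ does not depend on $h$, the formula for $e'(0)$ shows that $\int_0^1\ip Y{\dot\gamma}=0$ for all $Y\in\ft$, and that the jumps of $\dot\gamma$ have norm at most $\eps$. In particular $c\le|\dot\gamma|\le C$ for small $\eps$.

Consider the triples $(V,Y,\lambda)$ with $V$ periodic, $Y\in\ft$, $\lambda\in\R$ and
\begin{equation}\label{system}
V'+Y=\lambda\dot\gamma,\qquad\int_0^1\ip V{\dot\gamma}=0 .
\end{equation}
Such a triple is determined by the $n+d+1$ parameters $V(0),Y,\lambda$. Periodicity and the integral condition are $n+1$ linear equations, so the solutions form a space of dimension at least $d$. For a solution we have $2E\lambda=\int_0^1\ip{V'}{\dot\gamma}$. Up to sign, this is the sum of the inner products of $V$ with the jumps of $\dot\gamma$, so $|\lambda|\le C\eps\norm V_\infty$. Substituting $Y=\lambda\dot\gamma-V'$ in \eqref{second} gives
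\[
e''(0)=6E\lambda^2-2\norm{V'}_2^2-\int_0^1R(V,\dot\gamma,\dot\gamma,V).
\]
By positivity of the curvature, the Hessian of $f$ in the corresponding direction is at most
\begin{equation}\label{hess}
C\eps\norm V_\infty^2-c\big(\norm{V'}_2^2+\norm{V\wedge\dot\gamma}_2^2\big).
\end{equation}
The function $\psi=\ip V{\dot\gamma}$ has mean zero, so it is bounded by its total variation, and $\norm\psi_\infty\le C\norm{V'}_2+C\eps\norm V_\infty$. Moreover $|V|^2|\dot\gamma|^2=\psi^2+|V\wedge\dot\gamma|^2$ and $\norm V_\infty\le\norm V_2+\norm{V'}_2$. For small $\eps$ these combine to
\[
\norm V_\infty\le C\big(\norm{V'}_2+\norm{V\wedge\dot\gamma}_2\big).
\]
Thus \eqref{hess} is negative for small $\eps$, unless $V=0$. If $V=0$, then $\lambda=0$ and $Y$ vanishes along $\gamma$, so $Y=0$ by Step 1. The Hessian therefore pulls back to a negative definite form on the space of solutions of \eqref{system}, which proves Step 2.

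\emph{Step 3: conclusion.} Take also $\eps<\eta$. A further $C^2$-small perturbation makes $f$ a Morse function with $|f-E|<\eta$, and keeps the index bound on the compact set $\{\eta\le E\le2a\}$, cf.\ \cite[\S22]{Mil63}. We may assume that $2\eta$ and $a+\eta$ are regular values. Up to homotopy, the compact set $\{f\le a+\eta\}$ is obtained from $\{f\le2\eta\}$ by attaching cells of dimension at least $d$. The first set contains the image of $u$. The second contains $u(\partial \DD^j)$ and maps into $U$. Since $j<d$, the lemma follows.
\end{proof}

Part (1) of the following is a form of the theorem of Berger and Sugahara on circle orbits, see \cite{Sug82,GS94}.

\begin{cor}\label{detect}
Let $d\ge2$.
\begin{enumerate}
\item Every nontrivial character $\chi$ of $T$ is nontrivial on some $H_p$.
\item If $\xi$ is an equivariant complex line bundle and $H_p$ acts trivially on $\xi_p$ for every $p$, then $c_1(\xi)$ vanishes on $\pi_2(N)$.
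\end{enumerate}
\end{cor}

\begin{proof}
Let $\phi\colon\LL\to S^1$ be continuous with $\phi(I)$ finite. Then $\phi$ omits a value on a neighbourhood of $I$. By Lemma \ref{synge} with $j=1$, it has degree zero on every loop based at a point of $I$.

If (1) fails, this applies to $\phi(\gamma,g)=\chi(g)$. Take a based loop $g_s$ in $T$ on which $\chi$ has nonzero degree. After passing to a multiple, $s\mapsto g_sp$ is null-homotopic in $N$. Then $g_s$ lifts to a loop in $\LL$ based at $(p,1)$, a contradiction.

For (2), choose an invariant Hermitian connection and let $\phi(\gamma,g)$ be parallel transport along $\gamma$ followed by $g^{-1}$. By assumption $\phi(I)$ is finite. A smooth map $\sigma\colon S^2\to N$ defines a loop in $\Omega N\times\{1\}\subset\LL$, on which $\phi$ has degree $\pm\ip{c_1(\xi)}{\sigma}$.
\end{proof}

\begin{cor}\label{nocut}
Let $d\ge3$, and write the singular set $S=\{p: H_p\ne1\}$ as a union of closed sets $S_1$ and $S_2$. Suppose that a character $\chi$ is nontrivial on $H_{p_1}$ and on $H_{p_2}$, where $p_i\in S_i$. Then $\chi$ is nontrivial on $H_q$ for some $q\in S_1\cap S_2$. In particular $S$ is connected.
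\end{cor}

\begin{proof}
Assume there is no such $q$. After replacing $\chi$ by a power, it is trivial on $T_p$ whenever it is trivial on $H_p$. Define $\phi\colon I\to S^1\vee S^1$ by sending $(p,g)$ to $\chi(g)$ in the $i$-th circle if $p\in S_i$, and to the base point if $\chi(g)=1$. These three closed sets cover $I$ and the definitions agree on overlaps, so $\phi$ is continuous. As $S^1\vee S^1$ is an absolute neighbourhood retract, $\phi$ extends to a neighbourhood $U$ of $I$.

Let $\tau_i$ be a loop in $I$ that runs from a base point along a path in $N\times\{1\}$ to $(p_i,1)$, then around a circle in $\{p_i\}\times H_{p_i}$ on which $\chi$ is nontrivial, and returns along the same path. The classes $\phi_*\tau_i$ are nonzero powers of the two free generators of $\pi_1(S^1\vee S^1)$, so they do not commute.

Evaluation at $0$ is a fibration $\LL\to N$. Its fibre is the homotopy fibre of an orbit map $T\to N$, which is homotopy equivalent to the loop space of the Borel construction $N_T$. So the kernel of $\pi_1(\LL)\to\pi_1(N)$ is a quotient of $\pi_2(N_T)$ and is abelian. It contains $\tau_1$ and $\tau_2$, whose commutator therefore bounds a disc in $\LL$. By Lemma \ref{synge} with $j=2$ it bounds a disc in $U$, a contradiction.

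For the last claim, note that any two nontrivial subtori admit a character of $T$ that is nontrivial on both.
\end{proof}

\subsection{Preliminaries: fixed points of $3$-tori}

The next lemma is a special case of the classification of fixed point components in \cite{NW26}. Only degree two and odd dimensions are needed here. In that case the argument of Nienhaus and Wulle is short, and we include it.

\begin{lemma}\label{t3}
Let $T^3$ act isometrically with finite kernel on a closed positively curved manifold of odd dimension. Then every fixed point component $F$ has $H^2(F)=0$.
\end{lemma}

\begin{proof}
The dimension $f$ of $F$ is odd. If $f\ge3$, then $H^{f-1}(F)=0$ by Poincar\'e duality. So we may assume $f\ge5$. Suppose $0\ne x\in H^2(F)$.

By Sylvester--Gallai there are independent weights $\alpha,\beta$ at $F$ such that every weight in their span is a multiple of one of them. Let $S^1$ be the circle on which both vanish, $M'\supset F$ its fixed point component, and $T=T^3/S^1$. Let $F_\alpha,F_\beta\subset M'$ be the components containing $F$ of the fixed point sets of the circles in $T$ with Lie algebras $\ker\alpha$ and $\ker\beta$. Write their dimensions as $f+2a$ and $f+2b$, where without loss of generality $0<a\le b$. Then $\dim M'=f+2a+2b$. By the Connectedness Lemma, $F_\alpha\cap F_\beta=F$ and $F\to F_\alpha$ is $f$-connected. The same then holds for the Borel constructions, so $H^i_T(F_\alpha)\to H^i_T(F)$ is bijective for $i<f$. For $y\in H^i(F)$ with $i<f$, let $\bar y\in H^i_T(F_\alpha)$ be the class restricting to $y\otimes1$. This operation respects products of total degree less than $f$.

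Choose $y\in H^{f-2}(F)$ with $xy\ne0$. The equivariant integral of $\bar x\bar y$ over $F_\alpha$ is zero for degree reasons. By the localization formula \cite{AB84}, it equals the sum of the terms $\int_C(\bar x\bar y)|_C/e^T(\nu_C)$ over the components $C$ of $F_\alpha^T$, where $\nu_C$ is the normal bundle in $F_\alpha$. The term of $F$ is $\int_Fxy$ divided by a product of weights, and is nonzero. So there is a component $C\ne F$ with $\bar x|_C\ne0$. Fix $q\in C$.

We claim that $\bar v|_q=0$ for every $v$ of degree $2$ or $4$. If $\deg v$ divides $f-1$, a power of $v$ lies in $H^{f-1}(F)=0$. Then $\bar v$ is nilpotent and the claim follows. Otherwise $\deg v=4$ and $f=4j+3$. Now $v^jx=0$, so $\bar v^j\bar x=0$. A class in $H^*(C)\otimes H^*(BT)$ with nonzero restriction to $q$ is not a zero divisor, so again $\bar v|_q=0$.

Let $\nu$ be the normal bundle of $F_\alpha$ in $M'$. Along $F$ all its weights are multiples of $\beta$, so by the splitting principle
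\[
p_1^T(\nu)=\bar v_4+\bar v_2\beta+\kappa\beta^2
\]
for some $v_i\in H^i(F)$ and $\kappa\in\Q$. Restricting to $q$ gives $\sum\chi_j^2=\kappa\beta^2$, where the $\chi_j$ are the weights of $\nu_q$. Hence all $\chi_j$ vanish on $\ker\beta$. The fixed point component through $q$ of the corresponding circle thus has dimension at least $2b$. Since $f+4b\ge\dim M'$, it meets $F_\beta$ by Frankel's theorem, and so equals $F_\beta$. Then $q\in F_\alpha\cap F_\beta=F$, a contradiction.
\end{proof}

\subsection{Proof of the theorem}

Suppose that Theorem \ref{main:pi2} is false.\\[2mm]
\noindent\textbf{Reduction:} Let $M^n$, with its action of $T=T^5$, be a counterexample of minimal dimension. We may assume that $M$ is simply connected and carries an equivariant complex line bundle $\xi$ with $c_1(\xi)\ne0$ in $H^2(M)$.

\begin{proof}
A finite cover of $T$ acts on the universal cover of $M$, and its effective quotient is again a $5$-torus. Once $M$ is simply connected, $b_2(M)>0$ by the Hurewicz theorem, and the action lifts to every line bundle \cite{HY76}.
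\end{proof}

Let $\mu_p\in\fh_p^*$ be the weight of $H_p$ on $\xi_p$. A \emph{face} is a component of dimension at least two of the fixed point set of a closed subgroup of $T$. A face $N$ is $T$-invariant and totally geodesic. As $H^1(N)=0$, the sequence $0\to H^2(BT)\to H^2_T(N)\to H^2(N)$ is exact.

\begin{Def}
A face $N$ is \emph{coloured} if $c_1(\xi)$ vanishes in $H^2(N)$. Its \emph{colour} is then the element $z(N)\in H^2(BT)\subset\ft^*$ that maps to $c_1^T(\xi)|_N$. An \emph{edge} is a face that is a fixed point component of a $3$-dimensional subtorus. A point is \emph{special} if it lies on two edges of different colours.
\end{Def}

All edges are coloured, by Lemma \ref{t3}. A face contained in a coloured face is coloured and has the same colour. If $p$ lies in a coloured face $N$, then
\begin{equation}\label{line}
z(N)\in\ell_p:=\{z\in\ft^*: z|_{\fh_p}=\mu_p\}.
\end{equation}
Put $\Sigma=\{p\in M:\dim H_p\ge3\}$.

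\begin{lemma}\label{skeleton}
Let $N$ be a fixed point component of a subtorus, and let $K$ be the identity component of the kernel of the action on $N$. Then $N\cap\Sigma$ is nonempty and connected. If $\dim K\le2$, it is the union of the finitely many edges contained in $N$.
\end{lemma}

\begin{proof}
We use downward induction on $\dim K$. If $\dim K\ge3$, then $N\subset\Sigma$. Otherwise the singular set of $T/K$ on $N$ contains $N\cap\Sigma$, and it is nonempty and connected by Corollaries \ref{detect} and \ref{nocut}. It is a finite union of fixed point components of larger subtori, each of which meets $\Sigma$ in a nonempty connected set. If two of them intersect, their intersection contains another such component and hence meets $\Sigma$. This proves the first claim.

Let $\dim K\le2$ and $p\in N\cap\Sigma$. If $\dim H_p=3$, the fixed point component of $H_p$ through $p$ contains a $2$-dimensional orbit, so it is an edge in $N$. If $\dim H_p\ge4$, take a nonzero weight $w$ of $H_p$ on the tangent space of $N$. Any $3$-torus between $K$ and $\ker w$ defines an edge in $N$ through $p$.
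\end{proof}

\begin{lemma}\label{special}
Special points exist. If $p$ is special, then $\dim H_p=4$ and the fixed point component of $H_p$ through $p$ is a circle.
\end{lemma}

\begin{proof}
If there is no special point, Lemma \ref{skeleton} for $N=M$ shows that all edges have the same colour $z$. Let $p\in M$ be arbitrary. The fixed point component of $H_p$ through $p$ meets $\Sigma$, and the weight of $H_p$ on $\xi$ is constant along it. So $\mu_p=z|_{\fh_p}$ by \eqref{line}. Choose $m>0$ such that $mz$ is a character. Corollary \ref{detect}(2), applied to $\xi^{\otimes m}\otimes\C_{-mz}$, gives $c_1(\xi)=0$, a contradiction.

If $\dim H_p\le3$, at most one edge contains $p$. If $\dim H_p=5$, then $\ell_p$ is a single point. If the fixed point component of $H_p$ through $p$ is a face, it lies in every edge through $p$, so these have the same colour. In none of these cases is $p$ special.
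\end{proof}

For a special point $p$, the set $\ell_p$ is thus an affine line. Its direction is spanned by a character $\alpha_p$ of $T$ with kernel $H_p$.

In the next three lemmas we fix a special point $p$. Let $\Lambda\cong\Z^4$ be the character lattice of $H_p$. By a weight we mean a nonzero weight of $H_p$ on the tangent space at $p$, taken up to sign. The weights generate $\Lambda$, since the action is effective. If a subgroup $\Lambda'\subset\Lambda$ contains a weight, let $M(\Lambda')$ be the face through $p$ defined by the annihilator of $\Lambda'$ in $H_p$. Its tangent space is the sum of the fixed line and the weight spaces of the weights in $\Lambda'$. For a subspace $P\subset\Lambda\otimes\Q$ we write $M(P)=M(P\cap\Lambda)$.

The edges through $p$ are the faces $M(\Q w)$ with $w$ a weight, and we call $z(w)=z(M(\Q w))$ the colour of $w$. If $M(\Lambda')$ is coloured, every weight $w\in\Lambda'$ has its colour, because $M(\Z w)$ lies in both faces.

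\begin{lemma}\label{rules}
The colouring has the following properties.
\begin{enumerate}
\item If the weights in $\Lambda'$ lie on at most two lines, then $M(\Lambda')$ is coloured.
\item Every weight lies in a hyperplane of $\Lambda\otimes\Q$ that is spanned by weights and contains weights of only one colour.
\item Four independent weights that do not all have the same colour form a basis of $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) One of the lines, say $\Q w$, carries at least half of the total multiplicity. The coloured face $M(\Lambda'\cap\Q w)$ then has codimension at most $\frac12(\dim M(\Lambda')-1)$ in $M(\Lambda')$. Its inclusion is $2$-connected, and so induces an injection on $H^2$.

(2) Let $w$ be a weight. Sylvester--Gallai in $(\Lambda\otimes\Q)/\Q w$ gives distinct planes $P_1,P_2$, both containing $w$ and spanned by weights, such that all weights in $P=P_1+P_2$ lie in $P_1\cup P_2$. Say $\dim M(P_1)\le\dim M(P_2)$. We have
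\[
\dim M(P_1)+\dim M(P_2)-\dim M(P)=\dim M(\Q w)\ge3 .
\]
By the Connectedness Lemma in $M(P)$, the intersection $M(P_1)\cap M(P_2)$ is the edge $M(\Q w)$, and its inclusion into $M(P_1)$ is $3$-connected. So $M(P_1)$ is coloured, with colour $z(w)$. Now take weights $u\in P_1\setminus\Q w$ and $v\in P_2\setminus\Q w$. Their span meets $P_1\cup P_2$ in two lines, so $z(v)=z(u)=z(w)$ by (1).

(3) Suppose that the four weights generate $\Lambda'\ne\Lambda$. Then some weight is not in $\Lambda'$, so $M(\Lambda')$ has odd dimension less than $n$. The identity component of the kernel of $T$ on $M(\Lambda')$ lies in $H_p$ and is annihilated by four independent weights, so it is trivial. By minimality of $n$ we get $b_2(M(\Lambda'))=0$. Thus $M(\Lambda')$ is coloured and the four weights have the same colour.
\end{proof}

The use of a minimal counterexample to obtain unimodularity in (3) follows \cite{KWW21}. We now reduce modulo two, and write $[w]$ for the class of $w$ in $\Lambda/2\Lambda$. Fix two colours that occur at $p$ and call them red and blue.

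\begin{lemma}\label{mod2}
Any two distinct weights are part of a basis of $\Lambda$. In particular their classes are nonzero and distinct. Moreover there is a $2$-dimensional subspace $D\subset\Lambda/2\Lambda$ such that:
\begin{enumerate}
\item $D$ contains the class of no weight.
\item One coset of $D$ contains the classes of three red weights, and another those of three blue weights.
\item If $u,v$ are weights of different colours, then $\Z u+\Z v$ contains a weight with class $[u]+[v]$, and $[u],[v]$ span a complement of $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{rules}(2), the weights of any colour that occurs span a space of dimension at least three. So two independent weights can always be extended to four independent weights that do not all have the same colour, and these form a basis. In particular all weights are primitive, so distinct weights are independent. This proves the first claim.

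Choose a red and a blue hyperplane as in Lemma \ref{rules}(2), and surjective homomorphisms $h_r,h_b\colon\Lambda\to\Z$ vanishing on them. A weight $v$ that is not red forms a basis of $\Lambda$ together with three independent weights of the red hyperplane, so $h_r(v)=\pm1$. Likewise $h_b(v)=\pm1$ if $v$ is not blue. Modulo two, $(h_r,h_b)$ therefore takes the value $(0,1)$ on the weights of the red hyperplane, the value $(1,0)$ on those of the blue hyperplane, and the value $(0,0)$ on no weight. Its kernel $D$ satisfies (1) and (2).

In the situation of (3), Lemma \ref{rules}(1) shows that $\Z u+\Z v$ contains a third weight. Its class differs from $0$, $[u]$ and $[v]$, so it is $[u]+[v]$. By (1), none of the three nonzero classes in the span of $[u],[v]$ lies in $D$.
\end{proof}

For a torus $K$, let $K[2]$ be its $2$-torsion subgroup. Then $H_p[2]\cong\Z_2^4$ is dual to $\Lambda/2\Lambda$. Let $J_p\cong\Z_2^2$ be the annihilator of $D$ in $H_p[2]$. For $\iota\in H_p[2]$, let $M^\iota_p$ be the fixed point component of $\iota$ through $p$. We record one observation:
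\begin{equation}\label{twoweights}
\text{if $\iota\notin J_p$ and $1\ne\kappa\in J_p$, at most two weights are trivial on $\iota$ and $\kappa$.}
\end{equation}
Indeed, their classes lie in a $2$-dimensional space that meets $D$ in a line. This also shows that if there are two such weights, they are congruent modulo $D$.

\begin{lemma}\label{half}
For every $\iota\in H_p[2]\setminus J_p$, the codimension of $M^\iota_p$ is $\frac{n-1}2$.
\end{lemma}

\begin{proof}
The annihilator of $\iota$ contains two of the four elements of each coset of $D$. By Lemma \ref{mod2}(2) it contains the classes of a red and a blue weight. So $M_p^\iota$ is a face that is not coloured.

Let $\iota_1,\dots,\iota_4$ be the elements of $\iota J_p$, and $k_1,\dots,k_4$ the codimensions of the corresponding faces. Suppose $k_i+k_j\le n-2$ for some $i\ne j$. By the Connectedness Lemma, $M_p^{\iota_i}\cap M_p^{\iota_j}$ is then connected, of dimension at least two, and its inclusion into the smaller of the two faces is $2$-connected. The intersection is a coloured face, by \eqref{twoweights} and Lemma \ref{rules}(1). So one of the two faces is coloured, which we have just excluded. Hence $k_i+k_j\le n-1$ for all $i\ne j$.

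By Lemma \ref{mod2}(1), every weight is nontrivial on $J_p$, so it takes the value $-1$ on exactly two of the $\iota_i$. Therefore $k_1+k_2+k_3+k_4=2(n-1)$. It follows that $k_i+k_j=n-1$ for all $i\ne j$, and so all $k_i$ equal $\frac{n-1}2$.
\end{proof}

\begin{remark}
The pattern of Lemmas \ref{mod2} and \ref{half} is realized by the root system $D_4$, coloured by its three frames of orthogonal roots. This is the desmic configuration, familiar from the coloured Sylvester--Gallai theorem of Edelstein and Kelly \cite{EK66}. So the weights at a single point give no contradiction, and we have to compare several points.
\end{remark}

Fix a special point $p$ and weights $u,v$ at $p$ of different colours. By Lemma \ref{mod2}, their common kernel is a $2$-torus $K\subset H_p$. Let $L$ be the fixed point component of $K$ through $p$. The $3$-torus $T/K$ acts on $L$ with finite kernel and singular set $L\cap\Sigma$. Call a point \emph{$L$-special} if it lies on two edges of different colours that are contained in $L$. The point $p$ is $L$-special.

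\begin{lemma}\label{adjacent}
Let $q,q'$ be $L$-special. Then there is a weight $w$ at $q$ such that $z(w)\in\ell_q\cap\ell_{q'}$, and such that the kernel of $w$ in $\fh_q$ is contained in $\fh_{q'}$.
\end{lemma}

\begin{proof}
We use the preceding lemmas at $q$ and at $q'$. At $q$ there are weights $u_q,v_q$ of different colours that are trivial on $K$. Their common kernel is a $2$-torus, so it equals $K$. By Lemma \ref{mod2}(3), $K[2]$ is a complement of $J_q$ in $H_q[2]$. In the same way it is a complement of $J_{q'}$ in $H_{q'}[2]$.

The groups $H_q[2]$ and $H_{q'}[2]$ have index two in $T[2]\cong\Z_2^5$. So there is a subgroup $R\cong\Z_2^3$ with
\[
K[2]\subset R\subset H_q[2]\cap H_{q'}[2].
\]
Write $R\cap J_q=\{1,\kappa\}$ and $R\cap J_{q'}=\{1,\kappa'\}$, where $\kappa,\kappa'\notin K[2]$. Choose $\iota\in K[2]$ different from $1$ and $\kappa\kappa'$. Then neither $\iota$ nor $\iota\kappa$ lies in $J_q\cup J_{q'}$. By Lemma \ref{half} and Frankel's theorem,
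\[
M_q^\iota=M_{q'}^\iota,\qquad M_q^{\iota\kappa}=M_{q'}^{\iota\kappa}.
\]
The codimensions of these two faces add up to $n-1$, so their intersection $N$ is connected by the Connectedness Lemma. Thus $N$ is a fixed point component of $\langle\iota,\kappa\rangle$ that contains both $q$ and $q'$.

By Lemma \ref{mod2}(3), each of the three nonzero classes annihilating $K[2]$ is the class of a weight in $\Z u_q+\Z v_q$. One of these weights is trivial on $R$, and we call it $w$. It is a weight of $N$ at $q$. By \eqref{twoweights}, $N$ has at most one other weight $w'$ there. So $N$ is coloured by Lemma \ref{rules}(1), its colour is $z(w)$, and \eqref{line} gives $z(w)\in\ell_q\cap\ell_{q'}$.

The common kernel $\mathfrak n\subset\fh_q$ of the weights of $N$ acts trivially on $N$. So $\fh_{q'}$ contains $\mathfrak n$, as well as the Lie algebra $\mathfrak k$ of $K$. If $w'$ exists, then $[w']-[w]$ is a nonzero element of $D$. Hence $w'$ is not in $\Z u_q+\Z v_q$, and as this lattice is a direct summand, $w'$ is not in the span of $u_q,v_q$. In either case the span of the weights of $N$ meets the span of $u_q,v_q$ in the line through $w$. Taking annihilators gives $\mathfrak n+\mathfrak k=\ker w$.
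\end{proof}

\begin{cor}
Theorem \ref{main:pi2} holds.
\end{cor}

\begin{proof}
Let $S_1$ be the union of the edges in $L$ of colour $z(u)$, and $S_2$ the union of the other edges in $L$. By Lemma \ref{skeleton}, $S_1\cup S_2$ is the singular set of $T/K$ on $L$. The $2$-torus $T/\ker u$ acts on the edge $M(\Q u)\subset S_1$ with finite kernel, and $\alpha_p$ descends to it. By Corollary \ref{detect}(1), this edge contains a point $p_1$ such that $\alpha_p$ is nontrivial on $H_{p_1}$. In the same way we find $p_2\in M(\Q v)\subset S_2$.

Corollary \ref{nocut}, applied to $T/K$ acting on $L$, gives $q\in S_1\cap S_2$ such that $\alpha_p$ is nontrivial on $H_q$. This point is $L$-special, $\fh_q\ne\fh_p$, and $z(u)\in\ell_q$. Exchanging the roles of $u$ and $v$ gives an $L$-special point $q'$ with $\fh_{q'}\ne\fh_p$ and $z(v)\in\ell_{q'}$. Since neither $\ell_q$ nor $\ell_{q'}$ is parallel to $\ell_p$,
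\[
\ell_p\cap\ell_q=\{z(u)\},\qquad\ell_p\cap\ell_{q'}=\{z(v)\}.
\]
Apply Lemma \ref{adjacent} to $(p,q)$ and to $(p,q')$. We obtain weights $w,w'$ at $p$, of colours $z(u)$ and $z(v)$, with $\fh_p\cap\fh_q=\ker w$ and $\fh_p\cap\fh_{q'}=\ker w'$. Weights of different colours are independent, so $\fh_p\cap\fh_q\cap\fh_{q'}$ has dimension two. In other words, $\alpha_p,\alpha_q,\alpha_{q'}$ are linearly independent.

By Lemma \ref{adjacent} for $(q,q')$, the lines $\ell_q$ and $\ell_{q'}$ have a common point $z$. In the identity
\[
\big(z(u)-z(v)\big)+\big(z-z(u)\big)+\big(z(v)-z\big)=0,
\]
the three summands are multiples of $\alpha_p$, $\alpha_q$ and $\alpha_{q'}$, and the first is nonzero. This contradicts their independence.
\end{proof}

\section{Collapse}

To pass from symmetry to collapse we need two known results. The first is the fibration theorem of Cheeger, Fukaya and Gromov \cite{CFG92}, together with Rong's construction of invariant metrics with almost the same curvature bounds \cite{Ron96}. For this form see \cite[Theorems 0.3 and 3.1]{Ron99}, and \cite[Section 3]{Ron02} for a survey.

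\begin{theorem*}[Cheeger--Fukaya--Gromov, Rong]
Let $M_i$ be closed $n$-manifolds with $0<\delta\le\sec\le1$, converging to a space of dimension $n-k<n$. Then for large $i$ the universal cover of $M_i$ has a positively curved metric invariant under an effective action of $T^k$.
\end{theorem*}

The second is the injectivity radius estimate of \cite{FR99,PT99}.

\begin{theorem*}[Fang--Rong, Petrunin--Tuschmann]
A closed simply connected $n$-manifold with finite $\pi_2$ and $0<\delta\le\sec\le1$ has injectivity radius at least $i_0(n,\delta)>0$.
\end{theorem*}

In even dimensions the assumption on $\pi_2$ is not needed, as the injectivity radius is at least $\pi$ by \cite{Kli59}.

\begin{cor}
Corollaries \ref{main:covers} and \ref{main:finite} hold.
\end{cor}

\begin{proof}
For the injectivity radius we may assume that $n$ is odd. In Corollary \ref{main:covers}, the first theorem above gives a positively curved metric with $T^5$-symmetry on the universal cover of $M_i$, for large $i$. In Corollary \ref{main:finite} such a metric is given. In both cases $\pi_2$ is finite by Theorem \ref{main:pi2}, so the second theorem applies to the original metric. Since the diameter is at most $\pi/\sqrt\delta$, the finiteness statement follows from Cheeger's finiteness theorem \cite{Che70}.
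\end{proof}

\begin{cor}
Theorem \ref{main:collapse} holds.
\end{cor}

\begin{proof}
If $\dim X\le n-5$, Corollary \ref{main:covers} bounds the injectivity radii of the $M_i$ from below. Then the sequence does not collapse and $\dim X=n$, a contradiction.
\end{proof}

\begin{appendices}
\section{Collapse by four dimensions}\label{sec:example}

For completeness we verify that Theorem \ref{main:collapse} is sharp. The construction is the known one of tilting a circle in the total space of a circle bundle, cf.\ \cite{Put99,PRT99}.

\begin{lemma}
Let $M^n$ be closed, simply connected and positively curved with $b_2(M)>0$, and let a torus $T$ act isometrically on $M$ without fixed points. Then $M/T$ is a Gromov--Hausdorff limit of closed simply connected $n$-manifolds whose curvatures lie between two positive constants.
\end{lemma}

\begin{proof}
Let $Q\to M$ be a principal circle bundle with primitive Euler class, so that $Q$ is simply connected. Lift the action, and choose a $T\times S^1$-invariant metric for which $Q\to M$ is a Riemannian submersion. Let $\chi_p$ be the character by which $T_p$ acts on the fibre over $p$. There are finitely many pairs $(T_p,\chi_p)$, say $s$. Take a homomorphism $v\colon S^1\to T$ whose image lies in no isotropy group, and for an integer $m>0$ let $S^1$ act on $Q$ through
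\[
\zeta\mapsto\big(v(\zeta)^{s!},\zeta^m\big)\in T\times S^1 .
\]
An element $\zeta$ of prime order $r$ fixes a point over $p$ if and only if $v(\zeta)^{s!}\in T_p$ and $\chi_p(v(\zeta)^{s!})\zeta^m=1$. The first condition can hold for only finitely many primes $r$. If $r\le s$, the second says that $r$ divides $m$. If $r>s$, it holds for at most $s$ residues of $m$ modulo $r$. By the Chinese remainder theorem, the action is free for arbitrarily large values of $m$. The quotient is then a simply connected $n$-manifold.

Since the isotropy groups are finitely many proper closed subgroups, we can choose such $v_i$ with images becoming dense in $T$. Choose $m_i$ as above with $m_i/\norm{dv_i}\to\infty$. The resulting circles become dense in $T\times S^1$, so the quotients converge to $Q/(T\times S^1)=M/T$. Their directions converge to that of the fibre. By O'Neill's formula, the minimum and maximum of the curvature of the quotients therefore converge to those of $M$.
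\end{proof}

The Berger space $B^{13}$ is simply connected and positively curved \cite{Ber61}, and has $b_2=1$. Its isotropy group has rank three, so a maximal torus $T^4\subset SU(5)$ acts without fixed points, and with finite kernel. After rescaling, the lemma gives a sequence as in Theorem \ref{main:collapse} with $n=13$ and $\dim X=9$.
\end{appendices}

\end{document}
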